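\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem*{Hyp}{Hypothesis Z}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Small Covers of Knot Complements That Detect the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the complement of any knot with $c$ crossings has a cover
with at most $\exp(c^{O(1)})$ sheets in which a rational Betti number,
computed from a Seifert surface, determines the genus of the knot. This
bound assumes a zero-free half-plane for Dedekind zeta functions, of
which a proof has been announced. The main tool is unconditional. It is
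a form of L\"uck's approximation theorem whose error is the inverse
square root of the systole, in place of the inverse logarithm, and it
applies to Kleinian groups and to residually finite cubulated groups.
\end{abstract}

\section{Introduction}

Write $M$ for the exterior of a knot $K$ in $S^3$, and suppose that $K$
has a diagram with $c$ crossings. By Hempel's residual finiteness
theorem \cite{Hempel}, the finite covers of $M$ tell whether $K$ is
knotted. Broaddus \cite{Broaddus} asked how many sheets this takes, and
he found an explicit bound when the JSJ graph of $M$ is a path.
Kuperberg \cite{Kuperberg} obtained the bound $\exp(c^{O(1)})$ for all
knots from the generalized Riemann hypothesis. Baldwin and Sivek
\cite{BS} have shown that a zero-free half-plane suffices for his
argument.

These results separate genus zero from positive genus. We will show that
covers of the same size determine the genus itself, for every knot. That
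{\em some} finite cover does so was proved by Friedl and Vidussi
\cite{FV}. Friedl and Kim \cite{FK} gave a version for sutured manifolds,
and Herrmann \cite{Herrmann} gave a version for $L^2$-Betti numbers.
All three papers rest on virtual fibering, and none bounds the number of
sheets.

Our plan is to pass from Herrmann's theorem to a finite cover by
L\"uck's approximation theorem \cite{Luck94}. The obstacle is the rate of
approximation. For a cover whose shortest essential loop has length $L$,
the known general bound on the error is of order $1/\log L$
\cite{CW,LU}, and this leads to doubly exponentially many sheets. Clair
and Whyte \cite{CW} obtain better rates by assuming that there is little
spectrum near zero, but Grabowski \cite{Grabowski} has shown that the
logarithmic bound on that spectrum is nearly sharp in general.

We get around this with Theorem \ref{wallthm}. It gives an error of
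order $1/\sqrt L$, with no assumption on the spectrum, whenever length is
measured by a system of walls. The constant is explicit, so the theorem
can be applied to all knots at once, with the planes of $\HH$ as walls.
It also gives the rate $1/\sqrt L$ for every residually finite cubulated
group (Corollary \ref{cubecor}).

\section{Main Result}

All Betti numbers are rational. Seifert surfaces are connected and
oriented. The letter $C$ denotes an absolute constant, which may change
from one occurrence to the next. Once an $N$-sheeted cover $\wt M\to M$
has been chosen, we write $\wt Y$ for its pullback to any space $Y$ that
maps to $M$.

Let $F$ be a Seifert surface for $K$, and let $F_j$, $j\in\Z$, be its
consecutive lifts to the infinite cyclic cover of $M$. Let $X^m$ be the
region between $F_0$ and $F_m$. Thus $X^1$ is $M$ cut along $F$. Set
\[
\nu_m(F)=b_1\big(\wt{X^m},\wt{F_0}\big).
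\]
This number is found by linear algebra from $F$ and the permutation
representation of the cover.

For the trivial cover these numbers are classical. If $V$ is a Seifert
matrix of $F$, then $\nu_1(F)$ is the nullity of $V$. For $m\ge g(F)$,
$\nu_m(F)$ is the order of vanishing of $\det(V-tV^T)$ at $t=0$, so that
$g(F)-\nu_m(F)=\frac12\deg\Delta_K$. Lemma \ref{levellem} will show that
every finite cover satisfies
\begin{equation}
g(K)\ \ge\ g(F)-\big\lfloor \nu_m(F)/N\big\rfloor
\qquad (m\ge g(F)).
\label{seifertineq}
\end{equation}
This extends Seifert's inequality $g(K)\ge\frac12\deg\Delta_K$. Our aim
is a small cover in which it is an equality.

\begin{Hyp}
There is a $\delta>0$ such that no Dedekind zeta function vanishes in
the half-plane $\operatorname{Re}s>1-\delta$.
\end{Hyp}

This follows from the generalized Riemann hypothesis. Cureton and
Thorner have announced a formalized proof of it (see \cite[Section
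1]{BS}). Like Baldwin and Sivek, we keep it as a stated hypothesis. It
enters only in Lemma \ref{primelem}.

\begin{Thm}
Assume Hypothesis Z. Let $K$ be a knot with a diagram with $c\ge3$
crossings. Then its exterior has a connected cover with
$N\le\exp(c^C)$ sheets in which the following hold.
\begin{itemize}
\item[{\bf (a)}] A Seifert surface $F$ for $K$ has minimal genus if and
only if $\nu_1(F)<N$.
\item[{\bf (b)}] Every Seifert surface $F$ of genus at most $c$ satisfies
\[
g(K)=g(F)-\big\lfloor\nu_c(F)/N\big\rfloor .
\]
\end{itemize}
The cover is noncyclic if $K$ is nontrivial. Without Hypothesis Z, the
same holds with $N\le\exp\exp(c^C)$.
\label{mainthm}
\end{Thm}

In {\bf (b)} one may use the surface that Seifert's algorithm produces
from the diagram.

Section \ref{topsec} reduces the theorem to an estimate for the part of
a minimal genus surface lying in each JSJ piece. Section \ref{wallsec}
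proves the approximation theorem. Sections \ref{hypsec} and
\ref{seifsec} treat the two kinds of pieces, and Section \ref{assemblesec}
constructs the cover.

\section{Topology of Seifert Surfaces}
\label{topsec}

\subsection{Surfaces in the infinite cyclic cover}

We use a theorem of Scharlemann and Thompson \cite{ST}. Every Seifert
surface begins a sequence of Seifert surfaces which ends with one of
minimal genus, and in which each surface is disjoint from its
predecessor and has smaller genus.

\begin{Lem}
Fix an $N$-sheeted cover of $M$. Let $F$ be a Seifert surface and let
$m\ge\max(1,g(F))$. If $F$ does not have minimal genus, then
$\nu_1(F)\ge N$. In all cases there is a minimal genus Seifert surface
$R$ with
\[
0\le \nu_m(F)-N\big(g(F)-g(K)\big)\le 2m\,\nu_1(R).
\]
\label{levellem}
\end{Lem}

\begin{proof}
Call a lift of a Seifert surface to the infinite cyclic cover a {\em
level}. A level separates the two ends, so disjoint levels are ordered.
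For levels $S<S'$, let $Y$ be the compact connected region between them,
and put $b_k[S,S']=b_k(\wt Y,\wt S)$. Each component of $\wt Y$ meets
both $\wt S$ and $\wt{S'}$, so $b_0$ and $b_3$ vanish. Since
$2\chi(Y)=\chi(S)+\chi(S')$,
\begin{equation}
b_2[S,S']-b_1[S,S']=N\big(g(S)-g(S')\big).
\label{eulereq}
\end{equation}
For $S<S'<S''$, excision and the sequence of a triple give
\begin{equation}
\begin{gathered}
b_2[S,S']\le b_2[S,S''],\\
b_1[S',S'']\le b_1[S,S'']\le b_1[S,S']+b_1[S',S''].
\end{gathered}
\label{tripleeq}
\end{equation}

Let $t$ be the deck transformation taking $F_0$ to $F_1$. Suppose first
that $F$ does not have minimal genus. The Scharlemann--Thompson sequence
lifts to levels $F_0=S^0,S^1,\dots,S^d$ with $S^i<S^{i+1}<tS^i$ and
$1\le d\le m$. Then
\[
\nu_1(F)=b_2[F_0,F_1]\ge b_2[F_0,S^1]\ge N .
\]
Put $R_0=S^d$, so that $F_0<R_0<F_m$. If $F$ has minimal genus, we obtain
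the same ordering by taking $R_0$ to be a parallel copy of $F_0$.

With $R_j=t^jR_0$ we now have $R_{-m}<F_0<R_0<F_m<R_m$. Write
$e=N(g(F)-g(K))$. By (\ref{eulereq}) and (\ref{tripleeq}),
\[
e\le b_2[F_0,R_0]\le \nu_m(F)\le b_2[F_0,R_m]=e+b_1[F_0,R_m],
\]
and $b_1[F_0,R_m]\le b_1[R_{-m},R_m]\le 2m\,\nu_1(R)$.
\end{proof}

To prove Theorem \ref{mainthm} it is therefore enough to find a cover in
which
\begin{equation}
\nu_1(R)<\frac{N}{2c}\quad\text{for every minimal genus Seifert surface }R.
\label{goal}
\end{equation}
The trivial cover does this for the unknot. We assume from now on that
$K$ is nontrivial.

\subsection{Cutting along the JSJ tori}

Let $M_0,\dots,M_r$ be the pieces of the JSJ decomposition of $M$. Each
is hyperbolic, or is a torus knot exterior, a cable space or a composing
space \cite[Lemma VI.3.4]{JS}. In the last three cases the base orbifold
is planar and has negative Euler characteristic. By \cite[Lemmas 1 and
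2]{Broaddus}, which hold for all knots, the pieces have ideal
triangulations with at most $100c$ tetrahedra in total. Hence $r<100c$,
each piece has a simplicial triangulation with at most $Cc$ tetrahedra,
and each hyperbolic piece has volume at most $Cc$ \cite[Chapter
6]{Thurston}.

Let $p$ be a prime. We call a cover of $M$ {\em $p$-standard} if, over
each boundary torus $T$ of each piece, every component is the cover
associated to the subgroup $p\cdot\pi_1(T)$.

For $L^2$-Betti numbers we refer to \cite{Luck02}. We compute them using
the universal cover of the ambient manifold. The result is unchanged if
that manifold is replaced by a $\pi_1$-injective submanifold containing
the space in question. Herrmann's theorem \cite[Theorem 1.3]{Herrmann}
is the following. Let $S$ be an incompressible Thurston norm minimizing
surface, without disks or spheres, in a compact orientable irreducible
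$3$-manifold with empty or toroidal boundary. Let $X$ be the manifold
cut along $S$, and $S_+\subset\partial X$ the positive copy of $S$. Then
\begin{equation}
b^{(2)}_k(X,S_+)=0\quad\text{for all }k.
\label{herrmann}
\end{equation}

The next observation lets us discard terms from Mayer--Vietoris
sequences.
\begin{itemize}
\item[$(*)$] Let $Y$ be homotopy equivalent to a circle or a torus, with
infinite image in the ambient fundamental group. Then the $L^2$-Betti
numbers of $Y$ vanish. If some loop in $Y$ permutes the $N$ sheets in
cycles of length at least $k$, then $\wt Y$ has at most $N/k$
components, and its Betti numbers sum to at most $4N/k$.
\end{itemize}

For a Seifert surface $R$, put $R_i=R\cap M_i$ and let $X_i$ be $M_i$
cut along $R_i$.

\begin{Lem}
A minimal genus Seifert surface $R$ can be isotoped so that the
following hold.
\begin{itemize}
\item[{\bf (a)}] $R$ meets the JSJ tori in at most $3c$ curves. Each
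$R_i$ is incompressible, and $|\chi(R_i)|\le c$.
\item[{\bf (b)}] If $M_i$ is hyperbolic, every component of $R_i$ has
negative Euler characteristic. Otherwise $R_i$ is isotopic to a
horizontal surface or to a possibly empty union of vertical annuli.
\item[{\bf (c)}] All $L^2$-Betti numbers of $(X_i,R_{i+})$ vanish.
\item[{\bf (d)}] In every $p$-standard cover,
$\nu_1(R)\le\sum_i b_1(\wt X_i,\wt R_{i+})+CcN/p$.
\end{itemize}
\label{jsjlem}
\end{Lem}

\begin{proof}
Minimize the number of curves in which $R$ meets the tori. These curves
are then essential, each $R_i$ is incompressible, and no component of
$R_i$ is a disk or a boundary parallel annulus. Hyperbolic pieces contain
no essential annuli, and essential surfaces in Seifert fibered pieces
are horizontal or vertical \cite[Chapter VI]{Jaco}. This gives {\bf (b)}.

In particular, every annular component of an $R_i$ is vertical. The
fibers of adjacent Seifert pieces have different slopes, so each
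intersection curve has a component of negative Euler characteristic on
at least one side. Such a component has at most $3|\chi|$ boundary
circles. Since $\sum_i|\chi(R_i)|=2g(K)-1\le c$, we get {\bf (a)}.

The pair $(X,R_+)$ obtained by cutting $M$ along $R$ is glued together
from the pairs $(X_i,R_{i+})$. The gluing is along at most $Cc$ essential
annuli and tori, which meet $R_+$ in boundary circles. Observation $(*)$
applies to all of these, with $k=p$. The Mayer--Vietoris sequence gives
{\bf (d)}, and together with (\ref{herrmann}) it gives {\bf (c)}.
\end{proof}

\section{Betti Numbers from Walls}
\label{wallsec}

\subsection{The approximation theorem}

Let $\Gamma$ be a countable group. A {\em measured wall structure} on
$\Gamma$ \cite{CMV} is a $\sigma$-finite measure space of {\em walls}
with a measure preserving action of $\Gamma$. Each wall divides $\Gamma$
into two sets, measurably and equivariantly for left multiplication. The
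walls separating $x$ from $y$ are required to have finite measure, which
we write as $\ell(x^{-1}y)$. The function $\ell$ is symmetric and
subadditive.

There are two examples to keep in mind. If $\Gamma$ acts on a CAT(0)
cube complex, one takes the hyperplanes with counting measure. If
$\Gamma$ acts on $\HH$, one takes the geodesic planes with their
invariant measure, suitably scaled \cite{Robertson}. In both cases
$\ell(g)=d(o,go)$ for a base point $o$, where in the first case $d$ is
the edge metric.

Let $A=\sum_g A(g)g$ be an $m\times n$ matrix over $\Z\Gamma$. For a right
$\Gamma$-set $Q$, define
\[
A_Q:\ell^2(Q)^n\to\ell^2(Q)^m,\qquad (A_Qf)(x)=\sum_gA(g)f(xg).
\]
We write $A$ for $A_\Gamma$, and $\dim_\Gamma$ for von Neumann dimension.
Choose numbers $a\ge2$ and $w>0$ with
\[
a\ge\sum_{i,j,g}|A_{ij}(g)|,\qquad
w\ge\sum_{i,j}\ \sum_{g\,:\,A_{ij}(g)\ne0}\ell(g).
\]
Every $A_Q$ has norm at most $a$. We call $Q$ {\em $L$-deep} if no
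$g\neq1$ with $\ell(g)\le L$ fixes a point of $Q$.

\begin{Thm}
Let $\Gamma$ be a countable residually finite group with a measured wall
structure. If $L\ge4w$ and $Q$ is a nonempty finite $L$-deep
$\Gamma$-set, then
\[
\left|\frac{\dim\ker A_Q}{|Q|}-\dim_\Gamma\ker A\right|
\le 22\sqrt{\frac{nw\log a}{L}} .
\]
\label{wallthm}
\end{Thm}

The usual proof of approximation uses a polynomial in $A^*A$. To separate
singular values of size $\sigma$ from zero, its degree must be a power
of $1/\sigma$. We will construct operators that do the same job and whose
support grows only like $\log(1/\sigma)$.

We keep one ingredient of the usual proof. Let $D_Q(\sigma)$ be the number
of eigenvalues of $A_Q^*A_Q$ in $[0,\sigma^2]$, divided by $|Q|$. Let
$D(\sigma)$ be the von Neumann trace of the spectral projection of $A^*A$
for the same interval. For $0<\sigma<1$, L\"uck's estimate \cite{Luck94}
reads
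\begin{equation}
D_Q(\sigma)-D_Q(0)\le\frac{n\log a}{\log(1/\sigma)},\qquad
D(\sigma)-D(0)\le\frac{n\log a}{\log(1/\sigma)}.
\label{luckeq}
\end{equation}
The first inequality holds because the product of the nonzero
eigenvalues of $A_Q^*A_Q$ is a positive integer. The second follows from
the first by weak convergence of spectral measures along a residual
chain.

\subsection{Averaging over random partitions}

Fix $\eps>0$, and choose a set of walls by a Poisson process whose
intensity is $\eps$ times the wall measure. Write $x\sim y$ if no chosen
wall separates $x$ from $y$. This is a random partition of $\Gamma$ into
{\em blocks}. Its law is left invariant, and
\[
\Pr[1\sim g]=e^{-\eps\ell(g)}.
\]
Mukherjee and Recke \cite{MR} used these partitions to characterize the
Haagerup property.

Consider uniformly bounded random operators
$T:\ell^2(\Gamma)^k\to\ell^2(\Gamma)^{k'}$ that depend equivariantly on
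the partition. They are the matrices over the crossed product von Neumann
algebra of this probability preserving action. Writing $T(x,y)$ for the
matrix valued kernel of $T$, the trace and the $2$-norm are
\[
\tau(T)=\E\tr T(1,1),\qquad \|T\|_2^2=\E\sum_g|T(1,g)|^2,
\]
where $|\cdot|$ is the Hilbert--Schmidt norm. Dimensions of random
subspaces are measured by $\tau$. For nonrandom subspaces this agrees
with $\dim_\Gamma$. Call $T$ {\em block diagonal} if $T(x,y)=0$ unless
$x\sim y$. The mean $\bar T=\E T$ is a nonrandom equivariant operator,
and it satisfies $\|\bar T\|_2\le\|T\|_2$.

\begin{Lem}
Let $T$ be block diagonal. Then for all $s\ge0$,
\[
\sum_{\ell(g)>s}|\bar T(1,g)|^2\le e^{-\eps s}\,\|T\|_2^2 .
\]
\label{taillem}
\end{Lem}

\begin{proof}
The Cauchy--Schwarz inequality gives
$|\bar T(1,g)|^2\le\Pr[1\sim g]\cdot\E|T(1,g)|^2$. Now sum over $g$.
\end{proof}

The blocks may be infinite, and $T$ itself need not decay at any
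particular rate. The exponential decay comes from taking the mean.

\begin{proof}[Proof of Theorem \ref{wallthm}]
Put $u=\frac12\sqrt{nL/(w\log a)}$. If $u<1$ the asserted bound exceeds
$n$, so assume $u\ge1$. Set
\[
s=L/4,\qquad \sigma=a^{-u},\qquad \eps=\frac{4u\log a}{s},\qquad
\eta=a\sigma .
\]
Then $e^{-\eps s/2}=\sigma^2$ and $\eta\le\min(1,2/u)$. The right sides in
(\ref{luckeq}) equal $n/u$.

For each $x\in Q$, the map $g\mapsto xg$ is injective on
$\{\ell\le L/2\}$. So this set is finite. Moreover, if $T$ is a matrix
over $\C\Gamma$ supported on it, then $T_Q$ has the same $2$-norm and
trace as $T$, when traces on $Q$ are divided by $|Q|$. Note that
$s+w\le L/2$.

\emph{The upper bound.} Call the row $(i,x)$ of $A$ {\em intact} if
$xg\sim x$ whenever $A_{ij}(g)\ne0$ for some $j$. Let $J$ be the diagonal
projection onto the intact rows. Then $JA$ is block diagonal and
$\tau(1-J)\le\eps w$.

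Let $\Pi$ be the spectral projection of $(JA)^*JA$ for $[0,\sigma^2]$. The
intersection of its range with $\ker((1-J)A)$ has dimension at least
$\tau(\Pi)-\eps w$, and $\|Af\|\le\sigma\|f\|$ on that intersection.
Therefore
\[
\tau(\Pi)\le D(\sigma)+\eps w\le D(0)+n/u+\eps w .
\]
Let $h(x)=1/x$ for $x>\sigma^2$ and $h(x)=0$ otherwise. The operator
\[
B=h\big((JA)^*JA\big)(JA)^*
\]
is block diagonal, and $\|B\|_2\le\sqrt n/\sigma$. Since $B=BJ$, we have
$BA=1-\Pi$. As $A$ is not random, taking means gives $\bar BA=1-\bar\Pi$.

Let $B_0$ be the part of $\bar B$ supported on $\{\ell\le s\}$. Lemma
\ref{taillem} gives $\|\bar B-B_0\|_2\le\sigma\sqrt n$. Hence
$T=1-B_0A=\bar\Pi+(\bar B-B_0)A$ satisfies
\[
\|T\|_2\le\sqrt{\tau(\Pi)}+\eta\sqrt n .
\]
This matrix is supported on $\{\ell\le L/2\}$, and $T_Q$ is the identity
on $\ker A_Q$. Using $\tau(\Pi)\le n$, we conclude that
\begin{equation}
D_Q(0)\le\|T_Q\|_2^2=\|T\|_2^2\le D(0)+n/u+\eps w+3n\eta .
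\label{uppereq}
\end{equation}

\emph{The lower bound.} Call the column $(j,y)$ intact if $yg^{-1}\sim y$
whenever $A_{ij}(g)\neq0$ for some $i$. Let $J'$ project onto the intact
columns. Then $AJ'$ is block diagonal and $\tau(1-J')\le\eps w$. The
projection $\Lambda$ onto $\ker A\cap\operatorname{im}J'$ is therefore
block diagonal, and
\[
\theta:=\tau(\Lambda)\ge D(0)-\eps w .
\]
Let $\Lambda_0$ be the part of $\bar\Lambda$ supported on
$\{\ell\le s\}$. Since $A\bar\Lambda=0$, Lemma \ref{taillem} gives
\[
\tau(\Lambda_0)=\theta,\qquad\|\Lambda_0\|_2^2\le\theta,\qquad
\|A\Lambda_0\|_2\le a\sigma^2\sqrt n .
\]
The same three relations hold for $G=(\Lambda_0)_Q$ and $A_Q$.

Let $\Pi'$ be the spectral projection of $A_Q^*A_Q$ for $[0,\sigma^2]$.
Then $\|(1-\Pi')G\|_2\le\sigma^{-1}\|A_QG\|_2\le\eta\sqrt n$. Split the
trace of $G$ using $1=\Pi'+(1-\Pi')$ and apply the Cauchy--Schwarz
inequality to each term. This gives
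\[
\theta\le\sqrt{D_Q(\sigma)\,\theta}+n\eta
\le\tfrac12\big(D_Q(\sigma)+\theta\big)+n\eta .
\]
With (\ref{luckeq}) we obtain
\begin{equation}
D_Q(0)\ge D(0)-n/u-\eps w-2n\eta .
\label{lowereq}
\end{equation}

The errors in (\ref{uppereq}) and (\ref{lowereq}) are at most
$\eps w+7n/u$, which equals $22\sqrt{nw\log a/L}$.
\end{proof}

\begin{Cor}
Let $Y$ be a finite connected CW complex whose fundamental group is
residually finite and acts properly and cocompactly on a CAT(0) cube
complex. There is a constant $C_Y$ with the following property. If
$\wt Y$ is an $N$-sheeted cover with no essential edge loop of length at
most $L$, where $L\ge1$, then for all $k$,
\[
\big|\,b_k(\wt Y)/N-b^{(2)}_k(Y)\,\big|\le C_Y/\sqrt L .
\]
\label{cubecor}
\end{Cor}

\begin{proof}
The wall length is quasi-isometric to the word length. So for large $L$
the fiber of the cover is $L'$-deep with $L'$ proportional to $L$. In a
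chain complex, $b_k$ equals
$\dim\ker\partial_k+\dim\ker\partial_{k+1}$ minus the dimension of the
$(k+1)$-chains. Apply Theorem \ref{wallthm} to the two boundary
matrices. Bounded values of $L$ are absorbed in $C_Y$.
\end{proof}

\section{Hyperbolic Pieces}
\label{hypsec}

\subsection{The thick part}

Let $P$ be a compact connected orientable $3$-manifold with interior
$\HH/\Gamma$ of finite volume $v$. A triangulation coming from a diagram
may have very long edges, and then the number $w$ in Theorem
\ref{wallthm} is too large. We will use a cell structure adapted to the
geometry.

Fix a Margulis constant $\mu$. Discard from the $\mu$-thin part all tubes
of radius at most $2$, and shrink the remaining components by distance
$1$. Call the resulting tubes and cusp neighborhoods $V_j$. Let $U$ be
the closure of their complement, and $U^+$ its closed
$\frac14$-neighborhood. Every point of $U^+$ is within distance $3$ of the
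$\mu$-thick part, so the injectivity radius on $U^+$ is at least $1/C$. We
identify $P$ with the manifold obtained by cutting off the cusps at
distance $2$ from $U$.

Choose $o\in\HH$ lying over the $\mu$-thick part, and put
$\ell(g)=d(o,go)$. A finite cover of $P$ is {\em $L$-deep} if its fiber
is an $L$-deep $\Gamma$-set.

The next two lemmas are versions of standard facts, and are proved in
Appendices \ref{cellapp} and \ref{crossapp}. The first goes back to
J{\o}rgensen and Thurston (see \cite{KR}).

\begin{Lem}
The $V_j$ can be enlarged to disjoint solid tori and cusp neighborhoods
$V_j'$, within distance $\frac14$ of $V_j$, so that the closure $P_0$ of
their complement has a regular cell structure with at most $Cv$ cells.
Each cell is convex and has diameter at most $1$.
\label{celllem}
\end{Lem}

\begin{Lem}
Let $\gamma$ be a finite family of smooth arcs in $U$ of total length
$\lambda$. Let $S$ be a compact immersed surface with piecewise smooth
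boundary, whose part in $U^+$ has area $\alpha$. There is a
diffeomorphism $h$, supported in $U^+$ and isotopic to the identity,
such that $h(\gamma)$ misses $\partial S$ and crosses $S$ transversely in
at most $C\lambda\alpha$ points, none of them an endpoint of an arc.
Lengths, areas and crossings are counted with multiplicity.
\label{crosslem}
\end{Lem}

\subsection{Homology of deep covers}

\begin{Thm}
Let $S\subset P$ be a properly embedded, oriented, incompressible surface
all of whose components have negative Euler characteristic. The empty
surface is allowed. Let $X$ be $P$ cut along $S$, and put
$u=v+|\chi(S)|+2$. For $L\ge1$, every $L$-deep cover of $P$ with $N$
sheets satisfies
\[
\big|\,b_1(\wt X,\wt S_+)/N-b_1^{(2)}(X,S_+)\,\big|\le u^C/\sqrt L .
\]
\label{hypthm}
\end{Thm}

\begin{proof}
\emph{Step 1. Reducing the area.} Change the metric on the cusps, beyond
distance $1$ from $U$, to a warped product $dr^2+f(r)^2dx^2$ with $f$
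convex and constant near $\partial P$. The new metric has nonpositive
curvature and flat, totally geodesic boundary. Isotope $\partial S$ to a
union of disjoint closed geodesics.

We use the existence and embedding theorems for least area surfaces
(\cite[Sections 5 and 6]{HS}, \cite[Sections 5--7]{FHS}). Each component
of $S$ has a least area representative rel boundary. These are embedded
and disjoint, except that closed components may coincide or double cover
a one-sided surface. The surface $S$ is isotopic to an arbitrarily small
perturbation of their union.

The curvature of a minimal surface is at most the ambient sectional
curvature. By Gauss--Bonnet, the area of these representatives in the
unchanged part of $P$ is at most $2\pi|\chi(S)|$. Thus we may assume that
$S\cap U^+$ has area at most $Cu$. (For a similar use of least area
surfaces, see \cite{BD}.) Apply Lemma \ref{crosslem} to the $1$-skeleton
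of $P_0$, and move $S$ by $h^{-1}$. Now $S$ meets the $1$-skeleton in at
most $Cu^2$ points.

\emph{Step 2. Simplifying the intersections.} Let $\Sigma$ be the
$2$-skeleton of $P_0$. Among the surfaces isotopic to $S$ which are
transverse to $\Sigma$ and satisfy the bound of Step 1, choose one for
which $S\cap\Sigma$ has fewest components.

Then $S$ meets no $2$-cell in a circle. Otherwise an innermost circle
bounds a disk in the cell and a disk in $S$. Replacing the second disk by
a push-off of the first is an isotopy, since $P$ is irreducible. It
deletes components of $S\cap\Sigma$ and creates none.

Likewise, the part of $S$ in a $3$-cell or in a region $V'_j$ is
incompressible there. For the boundary of a compressing disk would bound
a disk in $S$ that meets $\Sigma$, and the same replacement would apply.

Hence $S$ meets the $2$-cells in arcs and the $3$-cells in disks. It meets
each $V_j'$ in disks and in annuli whose cores are essential in $P$. None
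of these disks and annuli is a component of $S$, so each has an arc of
$S\cap\Sigma$ in its boundary. The number of arcs, disks and annuli is
therefore at most $u^C$.

\emph{Step 3. A small cell complex.} Cutting $P_0$ along $S$ gives a
regular cell complex with at most $u^C$ cells. Cutting the $V_j'$ along $S$
gives at most $u^C$ irreducible manifolds whose fundamental groups are
subgroups of $\Z^2$ and inject in $\Gamma$. Each is a ball, a solid torus
or $T^2\times I$.

To $P_0$ cut along $S$, attach both copies of each disk of $S\cap V_j'$ as
$2$-cells. Then attach the balls just found as $3$-cells. This makes sense
because the boundary of such a ball contains no essential annulus and no
part of $\partial P$. Call the resulting regular complex $X'$, and put
$S'=S_+\cap X'$.

Each edge of $X'$ lies in a convex cell of diameter at most $1$. Since $P_0$
is connected, each vertex of $X'$ has a lift within distance $Cv$ of $o$.
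Since $X'$ has at most $u^C$ edges, each cell has a lift all of whose
vertices are within $u^C$ of $o$. Use these lifts as bases for the chain
complex of $(X',S')$ over $\Z\Gamma$. Every entry of the boundary
matrices is then $0$ or $\pm g$ with $\ell(g)\le u^C$. So these matrices
have $n,a,w\le u^C$. Theorem \ref{wallthm}, applied to $\partial_1$ and
$\partial_2$, gives
\begin{equation}
\big|\,b_1(\wt{X'},\wt{S'})/N-b_1^{(2)}(X',S')\,\big|\le u^C/\sqrt L .
\label{modeleq}
\end{equation}
If $L<4w$ this holds trivially after increasing $C$, because both terms
are bounded by the number of edges.

\emph{Step 4. The remaining pieces.} Let $Z$ be the union of the solid tori
and copies of $T^2\times I$ from Step 3. Let $A$ be the union of the
positive copies of the annuli of $S\cap V_j'$. Then
$(X,S_+)=(X'\cup Z,\,S'\cup A)$.

The space $X'\cap Z$ is obtained from the tori $\partial Z$ by deleting
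some tori and some annuli with cores essential in $P$. The space
$S'\cap A$ consists of essential circles. So every component of
\[
Z,\qquad A,\qquad X'\cap Z,\qquad S'\cap A
\]
is homotopy equivalent to a circle or a torus, and contains an embedded
edge loop of $X'$ that is essential in $P$. There are at most $u^C$ such
components.

An edge loop of this kind represents a conjugate of some $g\ne1$ with
$\ell(g)\le u^C$. As $\Gamma$ is torsion free and the cover is $L$-deep,
every cycle of $g$ on the fiber has length greater than $L/u^C$. By $(*)$
and the Mayer--Vietoris sequence,
\[
b_1^{(2)}(X,S_+)=b_1^{(2)}(X',S'),\qquad
\big|b_1(\wt X,\wt S_+)-b_1(\wt{X'},\wt{S'})\big|\le u^CN/L .
\]
The theorem now follows from (\ref{modeleq}).
\end{proof}

\subsection{Short elements as words}

To construct a deep cover we must relate the length $\ell$ to a
combinatorial presentation. Suppose $P$ has a simplicial triangulation
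with $t$ tetrahedra. Take the presentation of $\Gamma$ with generators
dual to the interior faces, relative to a maximal tree in the dual graph.
A loop that crosses the faces $k$ times represents a conjugate of a word
of length at most $k$. The next proof uses the bound on the area of a
geodesic triangle, in the manner of Cooper \cite{Cooper}.

\begin{Lem}
For $L\ge1$ there is a list of at most $e^{CL}$ nontrivial elements of
$\Gamma$, each of word length at most $te^{CL}$, such that every $g\ne1$
with $\ell(g)\le L$ has a power conjugate to an element of the list.
\label{wordlem}
\end{Lem}

\begin{proof}
The orbit of $o$ is uniformly separated, so there are at most $e^{CL}$
such elements $g$. Fix one of them, and consider the geodesic from $o$ to
$go$.

A chord of length $d$ in a lift of some $V_j$ can be replaced by a path
of length at most $\pi\sinh(d/2)$ on its boundary. For a horoball the
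length is $2\sinh(d/2)$. For a tube of radius $r$, let the endpoints
differ by $z$ along the axis and by the angle $\vartheta\in[0,\pi]$. The
claim then follows from
\begin{align*}
2\sinh^2(d/2)&=\cosh^2r\,(\cosh z-1)+\sinh^2r\,(1-\cos\vartheta)\\
&\ge\frac{2}{\pi^2}\big(z^2\cosh^2r+\vartheta^2\sinh^2r\big).
\end{align*}
So $g$ is represented by a loop $\gamma:S^1\to U$ of length at most
$e^{CL}$.

Put the vertices of the triangulation in general position, and straighten
the simplices. This gives a map $f:P\to\HH/\Gamma$ that immerses each
tetrahedron. It is homotopic to the inclusion. Horoballs are convex, so the
homotopy keeps $\partial P$ outside $U^+$. Hence $f$ has degree one over
$U^+$.

Each of the at most $4t$ faces has an image of area at most $\pi$. By
Lemma \ref{crosslem} we may move $\gamma$ within $U^+$ so that it misses
the images of the edges and crosses the images of the faces
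transversely, at most $te^{CL}$ times. The set
\[
\{(x,y)\in P\times S^1: f(x)=\gamma(y)\}
\]
is then a closed $1$-manifold, and a generic $y\in S^1$ has an odd number
of preimages in it. Some component therefore maps to $S^1$ with degree
$k\ne0$. Its projection to $P$ is a loop which represents the conjugacy
class of $g^k\neq1$ and crosses the faces at most $te^{CL}$ times. Put
the corresponding word on the list.
\end{proof}

\section{Seifert Fibered Pieces}
\label{seifsec}

For these pieces it is enough to unwrap the fiber.

\begin{Lem}
Let $R$ be as in Lemma \ref{jsjlem}, and let $M_i$ be Seifert fibered. In
every $p$-standard cover, $b_1(\wt X_i,\wt R_{i+})\le CcN/p$.
\label{seiflem}
\end{Lem}

\begin{proof}
\emph{Case 1.} Suppose $R_i$ is horizontal. Each component $Y$ of $X_i$
is an $I$-bundle with $\chi(Y)<0$. Its horizontal boundary has Euler
characteristic $2\chi(Y)$, and $Y\cap R_{i+}$ is a union of components of
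that boundary. Lemma \ref{jsjlem}{\bf (c)} forces
$\chi(Y\cap R_{i+})=\chi(Y)$. So $Y$ is a product and $Y\cap R_{i+}$ is
one of its ends. The relative homology vanishes in every cover.

\emph{Case 2.} Suppose $R_i$ is a union of vertical annuli. There are at
most $Cc$ of them. The sequence of the pair and the Mayer--Vietoris
sequence give
\[
b_1(\wt X_i,\wt R_{i+})\le b_1(\wt M_i)+b_1(\wt R_i)+b_0(\wt R_i).
\]
The regular fiber $h$ is primitive in a boundary torus, so all its cycles
have length $p$. By $(*)$, the last two terms are at most $CcN/p$.

The group $\pi_1(M_i)$ has $k\le Cc$ generators, and $h$ is central in it.
Let $H$ be the subgroup of a component of $\wt M_i$ with $d$ sheets. Then
$H\langle h\rangle$ has index $d/p$, so it is generated by at most $kd/p$
elements. Since $H/\langle h^p\rangle\cong H\langle h\rangle/\langle
h\rangle$, we get $b_1(H)\le 1+kd/p\le(k+1)d/p$. Summing over the
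components gives $b_1(\wt M_i)\le CcN/p$.
\end{proof}

\section{Assembling the Covering Space}
\label{assemblesec}

We follow Hempel \cite{Hempel} and Broaddus \cite{Broaddus} in gluing
covers of the pieces along characteristic covers of the tori. We follow
Kuperberg \cite{Kuperberg} in finding the prime from a system of
polynomial equations.

\subsection{Representations of the pieces}

Write $u(z)=\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$.
Let $k$ be a field. Call a pair of homomorphisms
$\rho_1,\rho_2:\pi_1(M_i)\to SL_2(k)$ {\em admissible} if the following
holds for each boundary torus, with basis $x,y$. After conjugating each
$\rho_j$ in $SL_2(k)$, we have
\begin{equation}
\rho_j(x)=\pm u(a_j),\qquad\rho_j(y)=\pm u(b_j),\qquad
a_1b_2-a_2b_1\ne0 .
\label{admeq}
\end{equation}
Suppose $k$ has characteristic $p$. Then (\ref{admeq}) shows that the
kernel of the resulting map from $\langle x,y\rangle$ to $PSL_2(k)^2$ is
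exactly $\langle x^p,y^p\rangle$.

\begin{Lem}
Every piece $M_i$ has an admissible pair over $\C$. If $M_i$ is hyperbolic,
$\rho_1$ may be taken to be a lift of the holonomy.
\label{pairlem}
\end{Lem}

\begin{proof}
For a hyperbolic piece, lift the holonomy to $SL_2(\C)$ and let $\rho_2$ be
the complex conjugate of the lift. The last condition in (\ref{admeq})
holds because $a_1$ and $b_1$ span a lattice in $\C$.

For a cable space or a composing space, the rational first homology of
each boundary torus injects in that of $M_i$. Two generic classes
$\phi_1,\phi_2\in H^1(M_i;\C)$ therefore restrict to a basis on every
boundary torus. Take $\rho_j=u\circ\phi_j$.

For a torus knot exterior, map $\pi_1(M_i)$ onto the group of the base
orbifold, realized as a Fuchsian triangle group with one cusp. This map
lifts to $SL_2(\C)$ because $H^2(M_i;\Z/2)=0$. The lift $\rho_1$ sends the
fiber to $\pm1$ and the meridian to a parabolic. Let $\rho_2=u\circ\phi$,
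where $\phi$ is the abelianization. The meridian and fiber form a basis
of the boundary torus, and $\phi$ is nonzero on the fiber. So the pair is
admissible.
\end{proof}

\subsection{Reduction modulo a prime}

\begin{Lem}
Let $m\ge2$. Consider at most $2^m$ integer polynomials in at most $m$
variables, with degrees at most $2^m$ and coefficients of at most $2^m$
bits. Suppose they have a common complex zero. Then they have a common
zero in a finite field of order at most $\exp\exp(m^C)$. Under
Hypothesis Z they have one in $\F_p$ for a prime $p\le\exp(m^C)$.
\label{primelem}
\end{Lem}

\begin{proof}
By \cite[Theorems 4 and 7]{Koiran} (see also \cite[Section
4]{Burgisser}), there is a zero with coordinates in $\Z[\theta,1/b]$. Here
$b$ is a positive integer, and $\theta$ is an algebraic integer with
minimal polynomial $f$. The numbers $\deg f$, $\log\|f\|$ and $\log b$ are
at most $\exp(m^C)$, where $\|f\|$ is the largest absolute value of a
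coefficient. For $p\nmid b$, any root of $f$ in a field of characteristic
$p$ gives a common zero in that field. The first assertion follows by
taking the least such $p$.

Let $W(p)$ be the number of roots of $f$ in $\F_p$. Under Hypothesis Z,
\[
\sum_{p\le x}W(p)\ \ge\ \operatorname{Li}(x)
-H(\deg f,\log\|f\|)\,x^{1-\delta}\log x\qquad(x>2)
\]
for a universal polynomial $H$. This is \cite[Proposition 5.1]{BS}, which
is deduced from \cite{FSW}. The primes dividing $b$ contribute at most
$\deg f\cdot\log_2b$ to the sum. The right side exceeds this for some
$x\le\exp(m^C)$.
\end{proof}

\begin{Lem}
Let $L\ge c$ be an integer. There are a prime $p>L$ and a connected
$p$-standard cover of $M$ that is $L$-deep over every hyperbolic piece.
It has at most $\exp\exp(L^C)$ sheets, and at most $\exp(L^C)$ under
Hypothesis Z.
\label{coverlem}
\end{Lem}

\begin{proof}
Each $\pi_1(M_i)$ has a presentation dual to a triangulation with at most
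$Cc$ tetrahedra. The relators, and suitable bases of the boundary tori,
are words of length at most $c^C$. Fix the pairs of Lemma \ref{pairlem}.
For each hyperbolic piece, fix the list of Lemma \ref{wordlem}.

We write one system of equations for all the pieces. Its unknowns are the
entries of the images of the generators, the entries of the conjugating
matrices and the numbers $a_j,b_j$ in (\ref{admeq}), and one more unknown
$z$. The equations say that the matrices have determinant one, that the
relators hold, and that the equalities in (\ref{admeq}) hold with the
signs of our fixed pairs. Inverses are written as adjugates.

There is one further equation, $z\Psi=1$. The polynomial $\Psi$ is the
product of the following factors:
\begin{itemize}
\item the integer $L!$;
\item the determinant $a_1b_2-a_2b_1$ for each boundary torus of each
piece;
\item for each listed word, whose image under $\rho_1$ we denote by $Y$,
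one of the polynomials $Y_{12}$, $Y_{21}$, $Y_{11}-Y_{22}$ that is
nonzero at the lifted holonomy.
\end{itemize}
The last choice is possible because the holonomy is faithful. So the
system has a complex solution.

There are at most $c^C$ unknowns and equations. An entry of a word of
length $k$ has degree at most $k$, and the absolute values of its
coefficients sum to at most $2^k$. By Lemma \ref{wordlem}, all degrees and
bit lengths in the system are thus at most $e^{CL}$. Lemma \ref{primelem}
applies with $m=L^C$ and gives a solution in a finite field $\F$. Its
characteristic $p$ exceeds $L$, since $L!$ is invertible in $\F$.

Let $G=PSL_2(\F)^2$. The solution gives a homomorphism from each
$\pi_1(M_i)$ to $G$. Right multiplication on $G$ then defines a cover of
$M_i$ with $|G|$ sheets, which may be disconnected. If $M_i$ is hyperbolic,
every listed word has nontrivial image in $G$. Hence so does every
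$g\ne1$ with $\ell(g)\le L$, and the cover is $L$-deep.

The reduced pairs are admissible. So over each boundary torus $T$, the
cover consists of $|G|/p^2$ copies of the cover associated to
$p\cdot\pi_1(T)$. The two covers over a JSJ torus are therefore
isomorphic. Gluing by such isomorphisms gives a cover of $M$ with
$|G|\le|\F|^6$ sheets. Any one of its components has the required
properties.
\end{proof}

\subsection{The final estimate}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take the cover of Lemma \ref{coverlem}. Let $R$ be any minimal genus
Seifert surface, positioned as in Lemma \ref{jsjlem}. For a hyperbolic
piece, Theorem \ref{hypthm} applies to $R_i$ with $u\le Cc$. The $L^2$-Betti
number vanishes by Lemma \ref{jsjlem}{\bf (c)}, so
\[
b_1(\wt X_i,\wt R_{i+})\le c^CN/\sqrt L .
\]
For a Seifert fibered piece, Lemma \ref{seiflem} gives the bound $CcN/p$.
There are at most $100c$ pieces, and $p>L$. Lemma \ref{jsjlem}{\bf (d)} now
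gives
\[
\nu_1(R)\le c^CN/\sqrt L .
\]
Neither the cover nor the constant depends on $R$. Taking $L$ to be a
sufficiently large fixed power of $c$, we obtain (\ref{goal}) with the
stated number of sheets. Parts {\bf (a)} and {\bf (b)} follow from Lemma
\ref{levellem}. Finally, the cover is noncyclic because each of its
boundary tori covers $\partial M$ with group $(\Z/p)^2$.
\end{proof}

The same argument applies to hyperbolic manifolds other than knot
complements, including closed ones.

\begin{Cor}
Assume Hypothesis Z. Let $P$ be a compact connected orientable
$3$-manifold, triangulated with $t$ tetrahedra, whose interior is
hyperbolic of finite volume. For each $n\ge2$, there is a regular cover
with $N\le\exp((t+n)^C)$ sheets in which
\[
b_1(\wt X,\wt S_+)\le N/n
\]
for every Thurston norm minimizing surface $S$ as in Theorem \ref{hypthm}
with $|\chi(S)|\le n$.
\end{Cor}

\begin{proof}
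Carry out the proof of Lemma \ref{coverlem} with $P$ as the only piece and
$L=(t+n)^C$. The kernel of $\pi_1(P)\to G$ defines an $L$-deep regular
cover. Since $v\le Ct$, the bound follows from Theorem \ref{hypthm} and
(\ref{herrmann}).
\end{proof}

\section{Conclusions}

Under the hypothesis used in \cite{BS} to detect knottedness with
$\exp(c^{O(1)})$ sheets, that many sheets also determine the genus. The
extension (\ref{seifertineq}) of Seifert's inequality is sharp in such a
cover for every knot.

The theorem has two limitations. First, it makes $\nu_1(R)/N$ small but
does not make it zero. So it does not show that the degree of a twisted
Alexander polynomial detects the genus in a cover of this size, and it
would be interesting to know whether that is true. Second, the matrices
that compute $\nu_c(F)$ are exponentially large. The cover is therefore
not by itself a certificate that can be checked in polynomial time, such
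as Lackenby \cite{Lackenby} obtains from hierarchies.

One may also ask for the best exponent in Corollary \ref{cubecor}. The
covers of a circle show that the error cannot in general be smaller than
$1/L$. We do not know whether $1/\sqrt L$ can be improved to this.

\appendix
\section{Appendices}

\subsection{A cell structure on the thick part}
\label{cellapp}

\begin{proof}[Proof of Lemma \ref{celllem}]
Let $\kappa>0$ be a small absolute constant, much smaller than the
injectivity radius on $U^+$. Choose a maximal $\kappa$-separated set in
each $\partial V_j$. For a lift $V$ of $V_j$ to $\HH$, let $V'$ be the
intersection of the supporting half-spaces of $V$ at the lifts of these
points. It is convex, contains $V$, and is invariant under the stabilizer
of $V$.

The tubes have radius at least $1$, so the principal curvatures of
$\partial V$ lie between $\tanh1$ and $\coth1$. For small $\kappa$ this has
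two consequences.

First, let $y$ be at distance $\kappa$ from $V$, and take a chosen point
within $\kappa$ of the projection of $y$ to $V$. Then $y$ lies beyond the
supporting plane at that point, by $\kappa-O(\kappa^2)>0$. So $V'$ is
contained in the $\kappa$-neighborhood of $V$. Its image $V_j'$ is a solid
torus or a cusp neighborhood, and these images are disjoint.

Second, a supporting plane comes within $3\kappa$ of $V$ only at points
within distance $1$ of its point of contact. So a set of diameter
$2\kappa$ that meets $\partial V'$ meets at most $C$ of the planes
defining $V'$.

Now take the Voronoi decomposition of a maximal $\kappa$-separated set in
$\HH/\Gamma$. The cells meeting $U$ are embedded convex polyhedra of
diameter at most $2\kappa$. By volume comparison there are at most $Cv$ of
them, and each has at most $C$ faces. Subdivide each cell meeting
$\partial V_j'$ by the planes just described. On shared faces and edges,
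pass to the common refinement. Each cell is cut into at most $C$ convex
pieces, and $P_0$ is a subcomplex of the result.
\end{proof}

\subsection{Counting crossings}
\label{crossapp}

\begin{proof}[Proof of Lemma \ref{crosslem}]
Choose a maximal $\kappa$-separated set in $U$, with $\kappa$ a small
absolute constant. For each of its points choose three smooth vector
fields which are supported in the $2\kappa$-ball about the point, are
orthonormal on the $\kappa$-ball, and have $C^1$-norm at most $C$. Call all
these fields $\xi_1,\xi_2,\dots$. Every point lies in at most $C$ of their
supports. Put
\[
h(x)=\exp_x\Big(\sum_j\omega_j\xi_j(x)\Big),
\]
where the $\omega_j$ are independent and uniform in $[-\kappa',\kappa']$.

If the absolute constant $\kappa'$ is small enough, then $h$ is a
$2$-Lipschitz diffeomorphism. It is supported in the interior of $U^+$ and
is isotopic to the identity. For $x\in U$, vary the three parameters of a
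$\kappa$-ball containing $x$ and hold the others fixed. Then $h(x)$ is a
uniformly bi-Lipschitz function of these three. Hence the distribution
of $h(x)$ has density at most $C$. By parametric transversality, almost
surely $h(\gamma)$ misses $\partial S$, is transverse to $S$, and has no
endpoint on $S$.

By subdividing $S$ and adding expectations, we may assume that it is
embedded. Let $k$ be the number of crossings, and let $\lambda_\eta$ be the
length of the part of $h(\gamma)$ within distance $\eta$ of $S$. Then
$k\le\liminf_{\eta\to0}\lambda_\eta/2\eta$. The part of the
$\eta$-neighborhood of $S$ that $h(U)$ can meet has volume at most
$2\eta(\alpha+o(1))$. Therefore
\[
\E\lambda_\eta\le C\lambda\eta\,(\alpha+o(1)).
\]
Fatou's lemma gives $\E k\le C\lambda\alpha$, so some $h$ has the required
properties.
\end{proof}

\end{document}
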